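\documentclass[a4paper,english]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
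\newcommand{\ip}[1]{\langle #1\rangle}

\title{Rational approximation beyond quadrics:\\
Diophantine exponents and slopes of the tangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the intrinsic Diophantine exponent of almost every real point on any split projective toric variety, for any polarization, together with the Hausdorff dimension of the set of points of the torus with exponent at least $\beta$. Both are given by the Harder--Narasimhan slopes of the tangent bundle. The formula for the exponent also holds on split del Pezzo surfaces of degree at least $4$. For the anticanonical height we prove the divergence half of Khintchine's theorem on every blow-up of projective space, split cubic surfaces included, and the full dichotomy wherever the upper bound in Manin's conjecture is known.
\end{abstract}

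\section{Introduction}

Let $X$ be a projective variety over $\Q$ with many rational points. How closely can a typical real point of $X$ be approached by rational points of $X$ of a given height? For $X=\PP^n$ the answer is contained in the theorems of Dirichlet, Khintchine and Jarn\'ik. It was found for spheres by Kleinbock and Merrill \cite{KM}, and for rational quadrics by Fishman, Kleinbock, Merrill and Simmons \cite{FKMSq}. Kleinbock and de Saxc\'e \cite{KS} then derived a good part of the theory on quadrics from a simplex lemma, and ended their paper by asking what can be done on other projective varieties.

This question has been answered for flag varieties. For these, de Saxc\'e \cite{saxce} computed the almost sure exponent and proved a Khintchine theorem, with respect to the Carnot--Carath\'eodory distance; see also \cite{PY}. Like the work of Ghosh, Gorodnik and Nevo \cite{GGN} on affine homogeneous varieties, these results depend on a semisimple group acting transitively on $X$. Without such a group, the simplex lemma of \cite{FKMSg} still bounds the exponent from above, but the bound sees only the dimensions of $X$ and of its linear span. On toric varieties and del Pezzo surfaces, what has been studied is the approximation of one fixed rational or algebraic point \cite{McR,huang,McS}. We do not know of an earlier determination of the exponent of a typical real point for either class.

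If $X$ has dimension $n$ and about $B^a$ rational points of height at most $B$, one might expect the exponent to be $a/n$. This already fails for scrolls, where the rational points gather on the fibres of a fibration. We show that on split toric varieties such fibrations are the only obstruction, and that their effect is measured exactly by the Harder--Narasimhan filtration of the tangent bundle. The resulting formula makes sense on every smooth projective variety, and we verify it on split del Pezzo surfaces of degree at least $4$ as well. When $X$ is a blow-up of $\PP^n$ with its anticanonical height, we go beyond the exponent and obtain a theorem of Khintchine type. No homogeneous dynamics is used.

The statements are collected in \S\ref{sec:results}. The proofs rest on two lemmas. The first, proved in \S\ref{sec:mean}, shows that suitable rational points of a torus are as evenly spread as the slopes allow. The second, proved in \S\ref{sec:pairs}, finds many well separated rational points on a blow-up of $\PP^n$. The theorems are deduced in \S\ref{sec:applications}, and \S\ref{sec:open} lists what remains open.

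\section{General setting and main results}\label{sec:results}

Throughout, $X$ is a smooth projective geometrically integral variety of dimension $n$ over $\Q$. We give $X(\R)$ the distance induced by a projective embedding, and ``almost every'' refers to Lebesgue measure. Let $H=H_L$ be a multiplicative height on $X(\Q)$ attached to a line bundle $L$. If $L$ is very ample, this is the usual height in the corresponding embedding, up to a bounded factor.

For a non-increasing function $\psi:(0,\infty)\to(0,\infty)$, let $W(\psi)$ be the set of $x\in X(\R)$ that are limits of a sequence of distinct points $v_i\in X(\Q)$ with
\[ \dist(x,v_i)\leq\psi\big(H(v_i)\big).\]
The {\sl intrinsic Diophantine exponent} of $x$, and the set of points with exponent at least $\beta$, are
\[ \beta(x)=\sup\{\beta\geq0\ |\ x\in W(q\mapsto q^{-\beta})\},\qquad
W_\beta=\{x\in X(\R)\ |\ \beta(x)\geq\beta\}.\]
For ample $L$ and irrational $x$ this is the exponent used in \cite{KS}.

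A numerical class $\alpha\in N_1(X)_\R$ of curves is {\sl movable} if $D\cdot\alpha\geq0$ for all effective divisors $D$. Consider the least concave function on $[0,n]$ lying above the points $(\rk\cF,c_1(\cF)\cdot\alpha)$, where $\cF$ runs over the coherent subsheaves of the tangent bundle $\cT_X$. Its slopes on the successive unit intervals,
\[ \mu_1(\alpha)\geq\dots\geq\mu_n(\alpha),\]
are the {\sl Harder--Narasimhan slopes} of $\cT_X$ with respect to $\alpha$; see \cite{GKP}. Their sum is $-K_X\cdot\alpha$. For $L$ big and $\beta>0$ we put
\begin{equation}\label{formulas}
\beta(X,L)=\sup_\alpha\frac{\mu_n(\alpha)}{L\cdot\alpha},
\qquad
d(\beta)=\sup_\alpha\sum_{i=1}^n\min\Big(1,\frac{\mu_i(\alpha)}{\beta\,L\cdot\alpha}\Big),
\end{equation}
where $\alpha$ runs over the non-zero movable classes. The idea that slopes of the tangent bundle govern the distribution of rational points is due to Peyre \cite{peyre}, who attaches slopes to individual points in order to correct Manin's conjecture.

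Our first two theorems concern {\sl split} toric varieties, those whose open orbit is $T=\mathbb{G}_m^n$ over $\Q$. We allow $L$ to be nef and big, so that singular projective toric varieties are covered by passing to a toric resolution.

\begin{theorem}[The almost sure exponent on toric varieties]\label{exponent}
Let $X$ be a smooth projective split toric variety and $L$ a nef and big line bundle. Then $\beta(X,L)$ is a positive rational number, and
\[ \beta(x)=\beta(X,L)\quad\text{for almost every }x\in X(\R).\]
Moreover, for almost every $x$, every $\beta<\beta(X,L)$ and \emph{all} sufficiently large $B$, there is $v\in X(\Q)$ with $H(v)\leq B$ and $\dist(x,v)\leq B^{-\beta}$.
\end{theorem}

For example, with the anticanonical height on a split toric Fano variety, the exponent takes the value $1/n$ suggested by Manin's conjecture if and only if $\cT_X$ is semistable with respect to some non-zero movable class. The next result extends the Jarn\'ik--Besicovitch theorem.

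\begin{theorem}[Hausdorff dimension on toric varieties]\label{dimension}
Let $X$ and $L$ be as in Theorem~\ref{exponent}. Then for every $\beta>0$,
\[ \dim_H\big(W_\beta\cap T(\R)\big)=d(\beta).\]
\end{theorem}

Both numbers are values of explicit linear programs, given in \S\ref{sec:mean}.

\begin{example}
Let $X\subset\PP^{p+q+1}$ be the rational normal scroll of type $(p,q)$, with $p\geq1$ and $q\geq p+2$. If $\alpha$ has degree $s$ on a fibre and $u$ on the negative section, then $L\cdot\alpha=u+qs$, $\mu_1=2u+(q-p)s$ and $\mu_2=2s$. The almost sure exponent is therefore $2/q$, whereas counting rational points would suggest $1$. The dimension has three regimes:
\[ d(\beta)=\begin{cases}
1+\frac{2}{q\beta}&\text{if }\ \frac2q\leq\beta\leq\frac{q-p}{q},\\[2pt]
1+\frac{2(2-\beta)}{(p+q)\beta}&\text{if }\ \frac{q-p}{q}\leq\beta\leq2,\\[2pt]
\frac2\beta&\text{if }\ \beta\geq2.
\end{cases}\]
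\end{example}

The formula for the exponent does not need a group action. By a {\sl split del Pezzo surface} of degree $9-k$ we mean here the blow-up of $\PP^2$ at $k\leq8$ rational points in general position. In degree at most $5$ these surfaces have finite automorphism groups.

\begin{theorem}[The almost sure exponent on del Pezzo surfaces]\label{delpezzo}
Let $X$ be a split del Pezzo surface and $L$ an ample line bundle. Then $\beta(x)\geq\beta(X,L)$ for almost every $x\in X(\R)$. If $X$ has degree at least $4$, then $\beta(x)=\beta(X,L)$ for almost every $x$.
\end{theorem}

We now take the anticanonical height and ask for the exact threshold. Let $r$ be the rank of $\Pic X$. The upper bound in Manin's conjecture is the statement that, for some dense Zariski open subset $X^\circ$,
\begin{equation}\label{manin}
\#\{v\in X^\circ(\Q)\ |\ H(v)\leq B\}\ll B(\log B)^{r-1}\qquad(B\geq2).
\end{equation}

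\begin{theorem}[Khintchine's theorem on blow-ups of projective space]\label{khintchine}
Let $n\geq2$, assume that there is a birational morphism $X\to\PP^n$ defined over $\Q$, and let $H$ be an anticanonical height. For $\psi$ non-increasing, consider the series
\begin{equation}\label{series}
\sum_{q\geq2}(\log q)^{r-1}\psi(q)^n.
\end{equation}
If it diverges, then $W(\psi)$ has full measure in $X(\R)$. If it converges and \eqref{manin} holds, then $W(\psi)$ has measure zero.
\end{theorem}

The bound \eqref{manin} is known for toric varieties \cite{BT} and for equivariant compactifications of vector groups \cite{CLT}. It is also known for split del Pezzo surfaces of degree $5$ \cite{breteche} and of degree $4$ \cite{BS}. Those of degree at least $6$ are toric, so we obtain the following unconditional statement.

\begin{corollary}
Let $X$ be a split del Pezzo surface of degree at least $4$, an iterated toric blow-up of $\PP^n$, or the blow-up of $\PP^n$ along a smooth subvariety of a rational hyperplane, with $n\geq2$ and with an anticanonical height. Then $W(\psi)$ has measure zero or full measure according as \eqref{series} converges or diverges.
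\end{corollary}

On a smooth cubic surface in $\PP^3$ with $27$ rational lines, Theorem~\ref{khintchine} shows that for almost every real point $x$ the inequality
\[ \dist(x,v)\leq H(v)^{-1/2}\big(\log H(v)\big)^{-7/2}\]
has infinitely many rational solutions on the surface. The exponent $7/2$ is best possible if \eqref{manin} holds. We do not prove \eqref{manin} for cubic surfaces, so there the convergence half remains conditional.

\section{Dirichlet polynomials and the mean value lemma}\label{sec:mean}

In this section $X$ and $L$ are as in Theorem~\ref{exponent}. We begin by expressing \eqref{formulas} in terms of the fan of $X$.

Let $u_1,\dots,u_R\in\Z^n$ be the primitive generators of the rays, and $D_1,\dots,D_R$ the corresponding divisors. The map $\alpha\mapsto(D_j\cdot\alpha)_j$ identifies the movable cone with
\[ \cA=\Big\{a\in\R_{\geq0}^R\ \Big|\ \sum_ja_ju_j=0\Big\}.\]
The fan being complete, every vector of $\R^n$ is a non-negative combination of the $u_j$. Hence $\cA$ contains a vector $\be$ whose entries are all positive integers. Since $L$ is big, it is $\Q$-linearly equivalent to a divisor $\sum\ell_jD_j$ with all $\ell_j>0$. We write $L\cdot z=\sum\ell_jz_j$ for $z\in\R^R$.

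For a subspace $V\subset\R^n$ put $a(V)=\sum_{u_j\in V}a_j$. The Harder--Narasimhan filtration is unique, hence $T$-invariant. Saturated invariant subsheaves of $\cT_X$ correspond to subspaces $V$ of the Lie algebra of $T$, and have rank $\dim V$ and degree $a(V)$; see \cite[\S2]{HNS}. So the $\mu_i(a)$ are the slopes of the concave envelope of the points $(\dim V,a(V))$, and it is enough to use the finitely many $V$ spanned by some of the $u_j$. In particular the maximum of $a(V)-\dim V$ is $\sum_i\max(\mu_i(a)-1,0)$, which gives
\begin{equation}\label{delta}
\delta(a):=\min_V\big(\dim V+a(\R^n)-a(V)\big)=\sum_{i=1}^n\min\big(1,\mu_i(a)\big).
\end{equation}
The slopes are homogeneous of degree one in $a$, so \eqref{formulas} becomes
\begin{equation}\label{LP}
\begin{aligned}
d(\beta)&=\max\{\delta(a)\ |\ a\in\cA,\ L\cdot a\leq1/\beta\},\\
1/\beta(X,L)&=\min\{L\cdot a\ |\ a\in\cA,\ \delta(a)=n\}.
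\end{aligned}
\end{equation}
The condition $\delta(a)=n$ is a finite system of rational linear inequalities, and $\be$ satisfies it. Thus $\beta(X,L)$ is a positive rational number, and the minimum is attained at a rational $a$. Note also that $d$ is continuous and positive, and that $d(\beta)=n$ if and only if $\beta\leq\beta(X,L)$.

For $v\in T(\R)=(\R^*)^n$, let $\log|v|\in\R^n$ be taken coordinatewise. For $0\leq t\leq n$ we use the Sobolev norm
\[ \|g\|_t^2=\int_{\R^n}|\hat g(m)|^2(1+|m|)^{t-n}\,dm,\qquad
\hat g(m)=\int g(\xi)e^{-i\ip{m,\xi}}\,d\xi.\]

\begin{lemma}[Mean value lemma]\label{meanvalue}
Let $a\in\cA$ be rational, let $t=\delta(a)$, and let $\gamma>0$ satisfy $\gamma\,L\cdot a<1$. There exist $s,\kappa>0$ and non-negative functions $h,f_P\in C_c^\infty(\R^n)$, with $h(0)>0$, such that for all large integers $P$:
\begin{enumerate}
\item[(i)] for each $\xi\in\Supp f_P$ there is $v\in T(\Q)$, with positive coordinates, such that $H(v)\leq P^s$ and $|\xi-\log v|\leq P^{-\gamma s}$;
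\item[(ii)] $\|f_P-h\|_t\ll P^{-\kappa}$.
\end{enumerate}
\end{lemma}

We need two standard preliminaries. For a tuple $y=(y_1,\dots,y_R)$ of positive integers, let $\Pi(y)\in T(\Q)$ be the point with positive coordinates such that
\[ \log\Pi(y)=\sum_j(\log y_j)\,u_j.\]

\begin{lemma}[Heights on the torus]\label{heights}
Let $\Omega\subset T(\R)$ be compact. If $\Pi(y)\in\Omega$, then $H(\Pi(y))\ll\prod y_j^{\ell_j}$. Conversely, each $v\in T(\Q)\cap\Omega$ is equal, up to the signs of its coordinates, to a point $\Pi(y)$ for which $H(v)\asymp\prod y_j^{\ell_j}$.
\end{lemma}

\begin{proof}
Let $\varphi:\R^n\to\R$ be linear on each cone of the fan, with $\varphi(u_j)=\ell_j$. The formula for toric heights \cite{BT,salberger} reads
\[ \log H(v)=\sum_p\varphi(\ord_pv)\log p+\varphi(-\log|v|)+O(1),\]
and the term $\varphi(-\log|v|)$ is bounded on $\Omega$. Since $L$ is nef, $\varphi$ is subadditive, which gives the first assertion. Since $X$ is smooth, $\ord_pv=\sum_jk_{p,j}u_j$ with non-negative integers $k_{p,j}$ supported on the rays of a single cone. Taking $y_j=\prod_pp^{k_{p,j}}$ gives the second.
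\end{proof}

Fix a smooth function $w\geq0$, supported in $[\frac12,2]$, with $w(1)>0$ and $\int w=1$. Consider the following two measures on $\R$:
\[ \nu_P=\frac1P\sum_{y\geq1}w(y/P)\,\delta_{\log(y/P)},\qquad \nu=w(e^\xi)e^\xi\,d\xi.\]
The Fourier transform $Z=\hat\nu_P$ is a Dirichlet polynomial of length $2P$. It is bounded uniformly in $P$, and comparing the sum with an integral gives
\begin{equation}\label{riemann}
Z(\tau)=\hat\nu(\tau)+O\big((1+|\tau|)/P\big).
\end{equation}

\begin{lemma}[Two bounds for $Z$]\label{dirichlet}
Fix an integer $k\geq2$ and real numbers $C\geq1$ and $\eta\in(0,\frac12)$. For every $\eps>0$,
\[ \int_{|\tau|\leq CP^k}|Z(\tau)|^{2k}\,d\tau\ll P^\eps.\]
Furthermore there is $\theta>0$ such that $Z(\tau)\ll P^{-\theta}$ for $P^\eta/C\leq|\tau|\leq CP^k$.
\end{lemma}

\begin{proof}
We have $|Z(\tau)|^k=P^{-k}\big|\sum_{y\leq(2P)^k}c(y)y^{-i\tau}\big|$, where $c(y)\ll P^{\eps/2}$ by the divisor bound. The mean value theorem for Dirichlet polynomials \cite[Theorem~9.1]{IK} bounds the integral by $O\big(P^{-2k}P^k\sum c(y)^2\big)=O(P^\eps)$.

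For $|\tau|\leq P^{1/2}$ the pointwise bound follows from \eqref{riemann} and the decay of $\hat\nu$. Otherwise, choose an integer $q\geq2$ such that $\lambda=|\tau|P^{-q}$ lies in $[P^{-3/2},P^{-1/2}]$; for large $P$ we have $q\leq k+1$. The $q$-th derivative of $\tau\log y$ has order of magnitude $\lambda$ on $[P/2,2P]$. By van der Corput's estimate \cite[Theorems~5.9, 5.11, 5.13]{titchmarsh}, the sum of $y^{-i\tau}$ over any subinterval is
\[ \ll P\lambda^{1/(2^q-2)}+P^{1-4/2^q}\lambda^{-1/(2^q-2)}.\]
Both terms save a power of $P$, because $\frac{3}{2(2^q-2)}<\frac4{2^q}$. Partial summation inserts the weight $w$.
\end{proof}

The link between these estimates and the slopes is the {\sl matroid union theorem} \cite[Corollary~42.1a]{schrijver}. It states that in a finite family $E$ of vectors, the largest size of a union of $k$ linearly independent subfamilies is
\[ \min_{S\subset E}\big(k\dim\operatorname{span}S+\#(E\smallsetminus S)\big).\]

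\begin{proof}[Proof of Lemma~\ref{meanvalue}]
Choose an integer $k\geq2$ such that $ka$ is integral, and put $b=ka+\be\in\cA$. If $k$ is large, then $\gamma\,L\cdot b<k-1$, and we can fix $s$ with $L\cdot b<s<(k-1)/\gamma$.

For each $j$, take $b_j$ copies of the image of $\nu_P$ under $\xi\mapsto\xi u_j$, and let $\sigma_P$ be the convolution of all these measures on $\R^n$. Define $h$ in the same way from $\nu$. Thus
\[ \hat\sigma_P(m)=\prod_jZ(\ip{m,u_j})^{b_j},\qquad \hat h(m)=\prod_j\hat\nu(\ip{m,u_j})^{b_j}.\]
The $u_j$ span $\R^n$ and all $b_j$ are positive, so $\hat h$ decays rapidly and $h\in C_c^\infty(\R^n)$. Since $\nu$ has a positive density near $0$, we have $h(0)>0$. Let $f_P=\sigma_P*\chi_P$, where $\chi_P$ is a fixed smooth probability density on the unit ball, rescaled to the ball of radius $P^{1-k}$.

The atoms of $\sigma_P$ lie in a fixed compact set. They have the form $\sum_j\log(y_j/P^{b_j})\,u_j$ with integers $y_j\asymp P^{b_j}$. As $\sum b_ju_j=0$, such an atom equals $\log\Pi(y)$, and $H(\Pi(y))\ll P^{L\cdot b}$ by Lemma~\ref{heights}. This proves (i).

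For (ii), put $\eta=1/(n+3)$. When $|m|\leq P^\eta$, \eqref{riemann} gives $\hat f_P(m)-\hat h(m)\ll P^{\eta-1}$, so this range contributes $O(P^{-1})$ to $\|f_P-h\|_t^2$. The contribution of $\hat h$ for $|m|>P^\eta$ is also $O(P^{-1})$. So is that of $\hat f_P$ for $|m|>P^k$, because $\hat\chi_P(m)\ll_A(|m|/P^{k-1})^{-A}$ for all $A$. The remaining frequencies lie in $O(\log P)$ dyadic shells, and it suffices to prove that for some $\theta>0$ and all $P^\eta\leq\varrho\leq P^k$,
\begin{equation}\label{shell}
\int_{\varrho/2\leq|m|\leq\varrho}|\hat\sigma_P(m)|^2\,dm\ll\varrho^{n-t}P^{-\theta}.
\end{equation}

Write $Z_j=|Z(\ip{m,u_j})|$. For each $m$ in the shell, some $j$ has $|\ip{m,u_j}|\asymp\varrho$. Applying the pointwise bound of Lemma~\ref{dirichlet} to one of the factors supplied by $\be$, we get
\[ |\hat\sigma_P(m)|^2\ll P^{-2\theta}\prod_jZ_j^{2ka_j}.\]
Now apply the matroid union theorem to the family containing $ka_j$ copies of $u_j$ for each $j$. By \eqref{delta} the minimum is $kt$. We obtain sets $I_1,\dots,I_k\subset\{1,\dots,R\}$ with $\sum_i\#I_i=kt$, such that each family $(u_j)_{j\in I_i}$ is linearly independent and each $j$ lies in at most $ka_j$ of the sets. Since $Z$ is bounded, H\"older's inequality yields
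\[ \int_{|m|\leq\varrho}\prod_jZ_j^{2ka_j}\,dm
\ll\int_{|m|\leq\varrho}\prod_{i=1}^k\prod_{j\in I_i}Z_j^2\,dm
\leq\prod_{i=1}^k\Big(\int_{|m|\leq\varrho}\prod_{j\in I_i}Z_j^{2k}\,dm\Big)^{1/k}.\]
In the $i$-th integral, complete the linear forms $\ip{m,u_j}$, $j\in I_i$, to a system of coordinates. Lemma~\ref{dirichlet} then bounds that integral by $O(\varrho^{n-\#I_i}P^\eps)$. The product is $O(\varrho^{n-t}P^\eps)$, and \eqref{shell} follows on taking $\eps=\theta$.
\end{proof}

\begin{remark}
The last step is a case of the rank one Brascamp--Lieb inequality, whose finiteness is governed by the same subspace conditions \cite{barthe}. Bounding a short factor pointwise and the rest in mean is a familiar device in the study of almost all short intervals; see for instance \cite{MR}.
\end{remark}

\section{Close pairs and the separation lemma}\label{sec:pairs}

In this section $n\geq2$, $\pi:X\to\PP^n$ is a birational morphism over $\Q$ with exceptional locus $E$, and $H$ is an anticanonical height. We identify $X\smallsetminus E$ with its image, and view $\R^n$ inside $\PP^n(\R)$ by $[\x]=(x_1/x_0,\dots,x_n/x_0)$. Cubes have sides parallel to the axes, distances in $\R^n$ are measured in the supremum norm, and $|\cdot|$ denotes Lebesgue measure on subsets of $\R^n$. Fix a closed cube $U_0$ of side at most $1$, disjoint from $\pi(E)$, and put
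\[ \rho(B)=\big(B(\log B)^{r-1}\big)^{-1/n}.\]
This is the typical spacing of the points of height at most $B$ according to Manin's conjecture.

\begin{lemma}[Separation lemma]\label{separation}
There are constants $c_1,C_1>0$ with the following property. For every cube $U\subset U_0$ and all $B\geq B_0(U)$, the cube $U$ contains a $\rho(B)$-separated set of at least $c_1|U|\rho(B)^{-n}$ rational points $v$, all with $H(v)\leq C_1B$ and with denominator at least $B^{1/(n+1)}$.
\end{lemma}

For split del Pezzo surfaces the lower bound on the total number of points is known \cite{FLS}. The separation is what we need here. It comes from the following count, which is in the spirit of Gallagher's overlap estimates \cite{gallagher}.

\begin{lemma}[Close pairs in residue classes]\label{pairs}
Let $U\subset\R^n$ be a cube of side $\omega\leq1$. Let $M\leq N$ and $M'\leq N'$, with $M,M'$ positive integers, and let $\rho>0$ be such that $\Delta=\rho NN'$ satisfies $1\leq\Delta\leq\min(N,N')$. Consider the pairs of non-proportional vectors $\x,\x'\in\Z^{n+1}$, lying in prescribed classes modulo $M$ and $M'$ respectively, such that
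\[ N<x_0\leq2N,\qquad N'<x_0'\leq2N',\qquad[\x],[\x']\in U,\qquad\big\|[\x]-[\x']\big\|\leq\rho.\]
Their number is $\ll_nNN'\Delta^n\big(|U|(MM')^{-n-1}+\Delta^{-1/3}\big)$.
\end{lemma}

\begin{proof}
By symmetry we may assume $N\leq N'$. Fix $(x_0,x_0')$ for which at least one pair exists. All pairs satisfy $|x_ix_0'-x_i'x_0|\leq4\Delta$ for every $i$. One of these integers is non-zero, so $\gcd(x_0,x_0')\leq4\Delta$. The convex body
\[ \cC_\omega=\{(s,s')\in\R^2\ |\ |s|\leq2\omega N,\ |sx_0'-s'x_0|\leq8\Delta\}\]
has area $O(\omega\Delta)$. Let $\lambda$ be the first minimum of $\cC_1$ with respect to $\Z^2$. A non-zero integer vector $(s,s')$ either has $|sx_0'-s'x_0|\geq1$, or is proportional to $(x_0,x_0')$ and then has $|s|\geq N/(4\Delta)$. Hence $\lambda\geq1/(8\Delta)$.

For each $i\geq1$, the difference of two admissible values of $(x_i,x_i')$ lies in $\cC_\omega\cap(M\Z\times M'\Z)$. By Minkowski's second theorem this set has $O(\omega\Delta/MM'+1+1/\lambda)$ elements. So the number of pairs with the given $(x_0,x_0')$ is
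\[ \ll(\omega\Delta/MM')^n+(1+1/\lambda)^n.\]
Summed over the $O(NN'/MM')$ choices of $(x_0,x_0')$, the first term gives the first term of the statement.

Put $\theta=\frac19\Delta^{-2/3}$. If $\lambda>\theta$, the second term is $O(\Delta^{n-1/3})$, which is acceptable. If $\lambda\leq\theta$, it is still $O(\Delta^n)$. It therefore remains to show that $\lambda\leq\theta$ for only $O(NN'\Delta^{-1/3})$ choices of $(x_0,x_0')$.

For such a choice, $\theta\cC_1$ contains a primitive vector $(s,s')$. As $8\theta\Delta<N$, we have $s\neq0$ and $|s'|\ll|s|N'/N$. Given $(s,s')$, the integer $sx_0'-s'x_0$ has $O(\theta\Delta)$ possible values. Each of them fixes $x_0$ modulo $s$, and $x_0$ then fixes $x_0'$. The total is
\[ \ll\sum_{1\leq|s|\leq2\theta N}\frac{|s|N'}{N}\cdot\theta\Delta\cdot\frac N{|s|}\ll\theta^2\Delta NN'\ll NN'\Delta^{-1/3}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{separation}]
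A point of $\PP^n(\Q)$ that is $p$-adically close to $\pi(E)$ has a smaller height on $X$ than a typical point. We first describe this gain by congruences.

\smallskip
\noindent{\sl Step 1: local conditions.}
The locus $E$ is a divisor with $r-1$ irreducible components $E_i$ over $\Q$. The Jacobian of $\pi$ has divisor $K_X-\pi^*K_{\PP^n}=\sum k_iE_i$, with all $k_i\geq1$. Choose $p_0$ so that $X$, $\pi$ and this relation extend to a smooth projective model at all primes $p>p_0$. For $x\in X(\Z_p)$ outside $E$, let $j_p(x)=\sum k_i(x\cdot E_i)_p$ be the valuation of the Jacobian at $x$; here $(x\cdot E_i)_p$ is the intersection multiplicity. Local heights of effective divisors are bounded below, so a rational point $v\in U_0$ with denominator $x_0$ satisfies
\begin{equation}\label{gain}
H(v)\ll x_0^{n+1}\prod_{p>p_0}p^{-j_p(v)}.
\end{equation}

Let $X_p$ be the set of $x\in X(\Z_p)$ with $\sum_i(x\cdot E_i)_p=1$. On this set $1\leq j_p\leq\max k_i$. Give each residue disc of $X(\Z_p)$ measure $p^{-n}$. A disc above a smooth point of $E(\mathbb{F}_p)$ meets $X_p$ in measure $p^{-n}(1-1/p)$, and there are only $O(p^{n-2})$ singular points. By the Lang--Weil estimate, $X_p$ has measure $c(p)/p+O(p^{-3/2})$, where $c(p)$ counts the geometric components of $E$ fixed by Frobenius. The prime ideal theorem gives
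\[ \sum_{p_0<p\leq z}c(p)/p=(r-1)\log\log z+O(1).\]

Let $\Lambda_{p,j}\subset\PP^n(\Z_p)$ be the image of $\{x\in X_p\ |\ j_p(x)=j\}$, and let $m_{p,j}$ be its measure for the uniform probability on $\PP^n(\Z_p)$. For fixed $p$ these sets are disjoint. By the change of variables formula,
\begin{equation}\label{local}
\sum_jp^jm_{p,j}=\frac{c(p)}p+O(p^{-3/2}),\qquad\text{and hence}\qquad\sum_jm_{p,j}\ll p^{-2}.
\end{equation}
We enlarge $p_0$ so that $\sum_{p>p_0}\sum_jm_{p,j}\leq\frac12$. By Hensel's lemma, if $j_p(x)=j$, any point congruent to $\pi(x)$ modulo $p^{2j+2}$ is the image of a point congruent to $x$ modulo $p^{j+2}$. Therefore $\Lambda_{p,j}$ is a union of classes modulo $p^{4j}$.

For an integer $J$ whose prime factors all exceed $p_0$, let $\Lambda_J$ be the set of $v\in\PP^n(\Q)$ that lie in $\Lambda_{p,j}$ whenever $p^j\,\|\,J$. This condition is defined modulo $J^4$ and has density $m(J)=\prod_{p^j\|J}m_{p,j}$. We claim that
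\begin{equation}\label{logs}
\sum_{J\leq z}Jm(J)\asymp(\log z)^{r-1}.
\end{equation}
The upper bound follows from \eqref{local} by an Euler product. For the lower bound, sum $Jm(J)$ over all $J$ with prime factors at most $z^\theta$. The result is $\gg_\theta(\log z)^{r-1}$, and by \eqref{local} the mean of $\log J$ for these weights is $O(\theta\log z)$. If $\theta$ is small enough, half of the sum comes from $J\leq z$.

\smallskip
\noindent{\sl Step 2: many points.}
Let $\rho=\rho(B)$ and $z=B^\eta$, where $\eta>0$ is small in terms of $n$ and $\max k_i$. For $J\leq z$ put $N_J=(BJ)^{1/(n+1)}$. Let $S_J$ consist of the points of $U\cap\Lambda_J$ that have denominator in $(N_J,2N_J]$ and lie in no $\Lambda_{p,j}$ with $p_0<p\leq z$ and $p\nmid J$. A point of $S_J$ determines $J$, so these sets are disjoint. By \eqref{gain}, all points of $S=\bigcup_JS_J$ have $H(v)\ll B$.

Take a set of classes in $\PP^n(\Z/M\Z)$ of density $m$. By M\"obius inversion, the number of rational points of $U$ in these classes with denominator in $(N,2N]$ is
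\[ \kappa_n|U|mN^{n+1}+O(M^{n+1}N^n),\]
where $\kappa_n>0$ depends only on $n$. Apply this to $\Lambda_J$, and subtract the counts for the sets $\Lambda_J\cap\Lambda_{p,j}$ to be removed. The error terms add up to $z^{O(1)}B^{n/(n+1)}=o(B)$. With \eqref{logs} we find, for $B\geq B_0(U)$,
\[ \#S\geq\tfrac12\kappa_n|U|B\sum_{J\leq z}Jm(J)-o(B)\gg|U|\rho^{-n}.\]

\smallskip
\noindent{\sl Step 3: few close pairs.}
The primitive vectors representing points of $S_J$ lie in at most $m(J)M^{n+1}$ classes modulo $M=J^4$. For $J,J'\leq z$ we apply Lemma~\ref{pairs} with $M'=J'^4$, $N=N_J$ and $N'=N_{J'}$. Its hypotheses hold for small $\eta$ and large $B$, and
\[ \Delta\geq B^{\frac{n-1}{n(n+1)}}(\log B)^{-\frac{r-1}n}.\]
As $n\geq2$, the term $\Delta^{-1/3}$ is at most $|U|(MM')^{-n-1}$ once $\eta$ is small and $B\geq B_0(U)$. The number of pairs of distinct points of $S$ at distance at most $\rho$ is therefore
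\[ \ll|U|\rho^n\sum_{J,J'\leq z}m(J)m(J')(N_JN_{J'})^{n+1}
=|U|\rho^nB^2\Big(\sum_{J\leq z}Jm(J)\Big)^2\ll|U|\rho^{-n}.\]
Cut $\R^n$ into cubes of side $\rho$. By Step 2 and the Cauchy--Schwarz inequality, $S$ meets $\gg|U|\rho^{-n}$ of them. At least $2^{-n}$ of these cubes are pairwise non-adjacent, and we keep one point in each. None of the implied constants depends on $U$.
\end{proof}

\section{Applications to Diophantine approximation}\label{sec:applications}

\subsection{Hausdorff dimension on toric varieties}

We use the notation of \S\ref{sec:mean}. On compact subsets of $T(\R)$, the distance of $X(\R)$ is locally comparable to the Euclidean distance in logarithmic coordinates.

\begin{proof}[Proof of Theorem~\ref{dimension}]
{\sl Upper bound.} Fix a compact set $\Omega\subset T(\R)$ and $0<\gamma<\beta$. For $i\geq1$ let
\[ S_i=\{v\in T(\Q)\cap\Omega\ |\ H(v)\leq e^{i/\gamma}\}.\]
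We claim that $S_i$ can be covered by $O(i^Re^{id(\gamma)})$ balls of radius $e^{-i}$.

For $v\in S_i$ take $y$ as in the second part of Lemma~\ref{heights}, and put $z_j=\log y_j$. Then $\sum z_ju_j=O(1)$ and $L\cdot z\leq i/\gamma+O(1)$. The vector $-\sum z_ju_j$ is a combination of the $u_j$ with bounded non-negative coefficients, so increasing the $z_j$ by bounded amounts gives a point of $\cA$. All $\ell_j$ being positive, it follows that there is $a\in\cA$ with
\begin{equation}\label{class}
L\cdot a\leq1/\gamma\qquad\text{and}\qquad z_j\leq ia_j+O(1)\quad\text{for all }j.
\end{equation}
Split $S_i$ into $O(i^R)$ groups according to the signs of the coordinates of $v$ and the integer parts of the $z_j$. Within one group the same $a$ can be used in \eqref{class}. Let $V$ attain the minimum in \eqref{delta} for this $a$. The class of $\log|v|$ modulo $V$ depends only on those $y_j$ with $u_j\notin V$, so it takes $O(e^{i(a(\R^n)-a(V))})$ values. A bounded piece of a translate of $V$ is covered by $O(e^{i\dim V})$ balls of radius $e^{-i}$. Each group thus needs $O(e^{i\delta(a)})$ balls, and the claim follows from \eqref{LP}.

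A point of $W_\beta$ in the interior of $\Omega$ lies within $e^{1-i}$ of $S_i$ for infinitely many $i$. By the Hausdorff--Cantelli lemma, these points form a set of dimension at most $d(\gamma)$. Now let $\gamma$ tend to $\beta$, and exhaust $T(\R)$ by compact sets.

\smallskip
{\sl Lower bound.} We use an iterated product, as in Kaufman's proof of the Jarn\'ik--Besicovitch theorem \cite{kaufman}; compare also \cite{PR}. By \eqref{LP}, there are rational $a\in\cA$ with $\beta\,L\cdot a<1$ for which $t=\delta(a)>0$ is arbitrarily close to $d(\beta)$. Fix one, and apply Lemma~\ref{meanvalue} with some $\gamma>\beta$.

Let $g_0\geq0$ be a non-zero smooth function with compact support in $\{h>0\}$. Define $g_{i+1}=g_if_{P_i}/h$, for integers $P_0<P_1<\dots$ to be chosen. Then
\[ g_{i+1}-g_i=\frac{g_i}h\,(f_{P_i}-h).\]
Multiplication by the function $g_i/h\in C_c^\infty(\R^n)$ is a bounded operator for $\|\cdot\|_t$. So, by Lemma~\ref{meanvalue}(ii), we can take $P_i$ so large that $\|g_{i+1}-g_i\|_t\leq2^{-i-2}\|g_0\|_t$.

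The functions $g_i$ then converge in this norm to a non-zero positive measure $\sigma$, with $\|\sigma\|_t<\infty$ and with compact support contained in every $\Supp f_{P_i}$. If $t<n$, then $\sigma$ has finite $t$-energy \cite[Theorem~3.10]{mattila}. If $t=n$, then $\sigma$ has a density in $L^2$. In both cases $\dim_H\Supp\sigma\geq t$. By Lemma~\ref{meanvalue}(i), for $\xi\in\Supp\sigma$ the point $\exp\xi$ is either rational or has exponent at least $\gamma$. Hence $\dim_H(W_\beta\cap T(\R))\geq t$.
\end{proof}

\subsection{The almost sure exponent}

\begin{proof}[Proof of Theorem~\ref{exponent}]
Rationality was noted after \eqref{LP}. If $\beta>\beta(X,L)$, then $d(\beta)<n$, so $W_\beta$ has measure zero by Theorem~\ref{dimension}.

Let $0<\gamma<\beta(X,L)$. By \eqref{LP} there is a rational $a\in\cA$ with $\delta(a)=n$ and $\gamma\,L\cdot a<1$. For this $a$, the norm in Lemma~\ref{meanvalue} is the $L^2$ norm, up to a constant. Let $U$ be a ball around $0$ on which $h\geq h(0)/2$. Then $f_P$ vanishes on a subset of $U$ of measure $O(P^{-2\kappa})$. By the Borel--Cantelli lemma, almost every $\xi\in U$ lies in $\Supp f_{2^i}$ for all large $i$. Thus, for almost every $x\in\exp U$ and all large $B$, there is $v\in T(\Q)$ with $H(v)\leq B$ and $\dist(x,v)\ll B^{-\gamma}$.

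Translation by a fixed element of $T(\Q)$ changes heights and distances by bounded factors, and the countably many translates of $\exp U$ cover $T(\R)$. Letting $\gamma$ tend to $\beta(X,L)$ along a sequence proves the last assertion of the theorem. That assertion implies $\beta(x)\geq\beta(X,L)$ almost everywhere.
\end{proof}

We turn to del Pezzo surfaces. The key point is that an optimal class $\alpha$ always comes from a toric blow-down.

\begin{proof}[Proof of Theorem~\ref{delpezzo}]
In degree at least $6$ the surface is toric, so assume that the degree is at most $5$. Movable classes are then the nef classes, and the nef cone is cut out by the finitely many $(-1)$-curves. Let $F$ run over the finitely many {\sl conic classes}, that is, the fibre classes of the conic bundles $X\to\PP^1$. All these curves and fibrations are defined over $\Q$. Put
\[ \cP=\{\alpha\text{ nef}\ |\ -K_X\cdot\alpha\geq2,\ \ 2F\cdot\alpha\geq1\text{ for all }F\},\qquad m=\min_{\alpha\in\cP}L\cdot\alpha.\]
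The differential of a conic bundle is a non-zero map $\cT_X\to\mathcal O(2F)$. So $\mu_2(\alpha)\leq\min(-K_X\cdot\alpha/2,\,2F\cdot\alpha)$, and hence $\beta(X,L)\leq1/m$.

\smallskip
{\sl Reduction to a toric surface.} Let $\alpha$ be a vertex of $\cP$ with $L\cdot\alpha=m$. We claim that $\alpha=\pi^*\alpha_Y$ for a birational morphism $\pi$ from $X$ onto a surface $Y$ equal to $\PP^2$, to $\PP^1\times\PP^1$, or to the blow-up of $\PP^2$ at one point.

Suppose first that $2F\cdot\alpha=1$ for at most one $F$. At a vertex, at least $r$ of the defining inequalities are equalities, so $\alpha$ is orthogonal to at least $r-2$ of the $(-1)$-curves. These are pairwise disjoint. Indeed, the sum of two $(-1)$-curves that meet is either a conic class or nef and big, and in both cases it has positive degree on $\alpha$. Contracting them gives a del Pezzo surface of Picard rank at most $2$, as required.

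Suppose next that $2F\cdot\alpha=2F'\cdot\alpha=1$ with $F\neq F'$. If $F\cdot F'\geq2$, then $K_X+F+F'$ is effective by Riemann--Roch. This would give $-K_X\cdot\alpha\leq1$, which is impossible. So $F\cdot F'=1$, and the two fibrations define a birational morphism onto $\PP^1\times\PP^1$. The sum of its exceptional curves is $K_X+2F+2F'$, which has degree at most $0$ on $\alpha$. These curves are therefore orthogonal to $\alpha$, and the claim is proved.

\smallskip
{\sl Lower bound.} On each of the three surfaces $Y$, one reads from the fan that $\mu_2(\alpha_Y)$ is the least of $-K_Y\cdot\alpha_Y/2$ and the numbers $2F\cdot\alpha_Y$, for $F$ a ruling of $Y$. Thus $\mu_2(\alpha_Y)\geq1$. Saturated subsheaves of $\cT_X$ and of $\cT_Y$ correspond to each other, and their first Chern classes differ by exceptional curves. Hence $\mu_2(\alpha)=\mu_2(\alpha_Y)$, and $\beta(X,L)=1/m$.

The class $L_Y=\pi_*L$ is ample and $L_Y\cdot\alpha_Y=m$, so $\beta(Y,L_Y)\geq1/m$. Moreover $\pi^*L_Y-L$ is effective and exceptional, so $H_L\ll H_{L_Y}\circ\pi$ away from the exceptional curves. Theorem~\ref{exponent}, applied to $Y$, gives $\beta(x)\geq1/m$ for almost every $x\in X(\R)$.

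\smallskip
{\sl Upper bound.} Let the degree be $4$ or $5$, so that \eqref{manin} holds for $H_{-K_X}$ on an open set $X^\circ$, which we may take disjoint from the $(-1)$-curves. Fix $\gamma>1/m$ and $\theta<1$ with $\theta m>1/\gamma$. Using a basis of $\Pic X$, attach to each $v\in X^\circ(\Q)$ a class $\alpha(v)$ such that $D\cdot\alpha(v)=\log H_D(v)+O_D(1)$ for all $D$. Its degree on each $(-1)$-curve is bounded below, so $\alpha(v)-CK_X$ is nef for a constant $C$.

If $H_L(v)\leq e^{i/\gamma}$ and $i$ is large, this nef class has $L$-degree less than $\theta mi$, so it lies outside $\theta i\cP$. Consequently
\[ H_{-K_X}(v)\ll e^{2\theta i}\qquad\text{or}\qquad H_F(v)\ll e^{\theta i/2}\ \text{ for some }F.\]
There are $O(i^{r-1}e^{2\theta i})$ points of the first kind. By Borel--Cantelli, almost no $x$ is within $e^{1-i}$ of one of them for infinitely many $i$. The points of the second kind project to $O(e^{\theta i})$ points of $\PP^1(\Q)$ under the relevant conic bundle. So the same conclusion holds for them, by Borel--Cantelli on $\PP^1(\R)$. Hence $\beta(x)\leq\gamma$ almost everywhere.
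\end{proof}

\subsection{Khintchine's theorem}

Given Lemma~\ref{separation}, the divergence half is an instance of the ubiquity method \cite{BDV}. We include the short argument.

\begin{proof}[Proof of Theorem~\ref{khintchine}]
By monotonicity, \eqref{series} converges if and only if $\sum_k2^kk^{r-1}\psi(2^k)^n$ does. If it converges and \eqref{manin} holds, the Borel--Cantelli lemma shows that $W(\psi)\cap X^\circ(\R)$ has measure zero.

Assume that the series diverges. It is enough to show that $W(\psi)$ has full measure in each cube $U_0$ as in \S\ref{sec:pairs}. Let $C_2$ be a Lipschitz constant for $\pi^{-1}$ on $U_0$, and set
\[ \rho_k=\rho(2^k),\qquad r_k=\min\big(\rho_k/2,\ \psi(C_12^k)/C_2\big),\qquad\delta_k=(r_k/\rho_k)^n.\]
Then $\sum\delta_k=\infty$. Fix a closed cube $U\subset U_0$. For large $k$, let $A_k$ be the union of the open balls of radius $r_k$ centred at the points given by Lemma~\ref{separation} with $B=2^k$. These balls are disjoint, and their number is $\asymp|U|\rho_k^{-n}$. Hence $|A_k|\asymp|U|\delta_k$. The denominators of the centres tend to infinity, so $\limsup A_k\subset W(\psi)\cap U$.

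For $k<l$, a ball of $A_k$ meets $O((r_k/\rho_l)^n+1)$ balls of $A_l$, by separation. Therefore
\[ |A_k\cap A_l|\ll|U|\rho_k^{-n}\big((r_k/\rho_l)^n+1\big)r_l^n\leq|U|\big(\delta_k\delta_l+2^{k-l}\delta_l\big).\]
The divergence Borel--Cantelli lemma now gives
\[ |\limsup A_k|\geq\limsup_{K\to\infty}\frac{\big(\sum_{k\leq K}|A_k|\big)^2}{\sum_{k,l\leq K}|A_k\cap A_l|}\gg|U|,\]
with a constant independent of $U$. By the Lebesgue density theorem, $W(\psi)$ has full measure in $U_0$.
\end{proof}

\section{Further directions and open problems}\label{sec:open}

\noindent\textbf{Rationally connected varieties.}
Let $X$ be rationally connected and $L$ ample, and restrict \eqref{formulas} to Galois-invariant classes. We conjecture that $\beta(x)=\beta(X,L)$ for almost every $x$ in the closure of $X(\Q)$. Besides the cases proved here, this agrees with the known exponents of nonsingular quadrics \cite{FKMSq} and of Grassmannians \cite{saxce}. For split cubic surfaces, the proof of Theorem~\ref{delpezzo} shows that the conjecture would follow from \eqref{manin}, even with $B^{1+\eps}$ on the right.

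\bigskip

\noindent\textbf{Non-split tori.}
When the torus is not split, conjugate rays share a single algebraic integer as their variable. They can then no longer be distributed among the sets $I_1,\dots,I_k$ in the proof of Lemma~\ref{meanvalue}. A substitute for this step would seem to require mean values of Hecke $L$-functions over thin families of characters.

\bigskip

\noindent\textbf{Khintchine's theorem on other toric varieties.}
We expect \eqref{series} to be the right criterion for the anticanonical height whenever $\cT_X$ is stable with respect to some movable class. By \cite[Theorem~1.1]{HNS}, a smooth projective toric surface whose tangent bundle is stable for some polarization is an iterated blow-up of $\PP^2$, so it is covered by Theorem~\ref{khintchine}. The same paper gives a toric Fano threefold with stable tangent bundle and no birational morphism to $\PP^3$, which is a natural test case.

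\bigskip

\noindent\textbf{Badly approximable points.}
On quadrics, the simplex lemma produces many badly approximable points \cite{KS}. On a blow-up of $\PP^n$ with $r\geq2$, the extra logarithms in Lemma~\ref{separation} work against their existence. Is there an irrational point $x$ outside the exceptional locus with $\dist(x,v)\gg H(v)^{-1/n}$ for all rational points $v$ near $x$? We do not know the answer even for the blow-up of $\PP^2$ at one point.

\end{document}
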